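\documentclass[reqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,mathrsfs}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lem}[Theorem]{Lemma}
\newtheorem{Prop}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Theorem]{Definition}
\newtheorem{Rem}[Theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Imm}{Im}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ev}{ev}
\newcommand{\Det}{\mathrm{det}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mcA}{\mathcal{A}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcS}{\mathcal{S}}
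\newcommand{\mcV}{\mathcal{V}}
\newcommand{\mcW}{\mathcal{W}}
\newcommand{\mcX}{\mathcal{X}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfg}{\mathfrak{g}}
\newcommand{\mfk}{\mathfrak{k}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfn}{\mathfrak{n}}
\newcommand{\mfu}{\mathfrak{u}}
\newcommand{\bn}{\mathbf{n}}

\title{Quantum $U(r,s)$ and its irreducible representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the irreducible $*$-representations of quantum $U(r,s)$, the Drinfeld double coideal attached to a quantum Grassmannian, for all $r\geq s\geq1$, all $0<q<1$ and all values of the real parameter of the coideal. They correspond to pairs of irreducible unitary representations of covers of the classical groups $U(r-k,s-k)$ and $U(k,k)$, for $0\leq k\leq s$, subject to explicit conditions. The case $r=s=1$ is the classification of De Commer and Dzokou Talla for quantum $SL(2,\R)$. We also show that the irreducible $*$-representations of any real semisimple quantum group are admissible, so that its group C$^*$-algebra is of type I.
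\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a real semisimple Lie group with maximal compact subgroup $K$, and let $\mfu$ be the compact form of its complexified Lie algebra. For $0<q<1$, the theory of Letzter \cite{Let99} deforms the inclusion $\mfk\subseteq\mfu$ into a coideal $*$-subalgebra $U_q(\mfk)\subseteq U_q(\mfu)$. De Commer and Dzokou Talla \cite{DCDz} proposed to quantize $G$ by the Drinfeld double of this coideal and its orthogonal coideal, and De Commer \cite{DC24} constructed the corresponding C$^*$-algebra $C_q^*(G)$. The basic problem is to find the irreducible $*$-representations.

For complex $G$, much is known \cite{Ara17,VY20}. Among the other non-compact simple groups, it appears that only $SL(2,\R)$ has been treated. Its admissible irreducible $*$-representations were listed in \cite{DCDz}, and the list contains series which have no classical limit. Gaudillot-Estrada then classified the simple modules without a unitarity assumption \cite{GE25}. In \cite{GE26} he describes the general case as unknown, and suggests that it is governed by the action of $K_{\C}$ on $G_{\C}/K_{\C}$. Even admissibility enters as a hypothesis, both in \cite{DCDz} and in the type I criterion of \cite{DC24}.

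We first remove the admissibility hypothesis for every $G$ (Theorem \ref{TheoAdm}). We then extend the classification of \cite{DCDz} from $SL(2,\R)\cong SU(1,1)$ to the groups $U(r,s)$ of arbitrary real rank (Theorems \ref{TheoClass} and \ref{TheoMain}). Here the quantization depends on a real parameter $a$, and the irreducible $*$-representations are parametrized by
\[
\bigsqcup_{k=0}^{s}\ \Big\{\pi_+\in \widehat{U}(r-k,s-k)\ \Big|\ |\Imm\lambda_i(\pi_+)|<\tfrac{\pi}{2|\log q|}\Big\}\times\Big\{\pi_-\in\widehat{U}(k,k)_{r-s-2a}\ \Big|\ \lambda_i(\pi_-)\in\R\Big\}.
\]
The $\lambda_i$ are the coordinates of the infinitesimal character. The set $\widehat{U}(k,k)_\theta$ consists of the irreducible unitary representations of the universal cover which become single-valued on $U(k)\times U(k)$ after twisting by $1\boxtimes\Det^{-\theta}$. The terms with $k>0$ account for the additional series of \cite{DCDz}. We also classify the non-unitary simple modules and compute the $K$-multiplicities.

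The method is to compare the quantum and the classical modules inside the module category of an affine Hecke algebra of type C. Several ingredients are borrowed. The functors to Hecke modules go back to Etingof, Freund and Ma \cite{EFM09}, with a version for $U_q(\mathfrak{gl}_N)$ due to Jordan and Ma \cite{JM11}. Their compatibility with Hermitian forms in the classical case was found by Ciubotaru and Trapa \cite{CT11}. The passage from affine to graded Hecke algebras is due to Lusztig \cite{Lus89}, and its effect on unitarity was studied in \cite{BM93,BC13,Sol12}. A single such functor sees only finitely many $K$-types. Our contribution is to use an infinite tower of them, which determines a simple module and detects its unitarity, and to match the quantum towers with the classical ones.

The \emph{first section} treats admissibility for general $G$. The \emph{second section} constructs quantum $U(r,s)$. The \emph{third section} contains the classification, and the \emph{fourth section} indicates what remains open.

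\section{Admissibility for Drinfeld doubles of coideals}

Fix $0<q<1$. Let $U=U_q(\mfu)$, where $\mfu$ is compact semisimple or $\mfu=\mfu(N)$. As in \cite{DCDz}, the raising generators satisfy $\Delta(e_i)=e_i\otimes1+k_i\otimes e_i$. Let $U^{\geq0}$ be the subalgebra generated by the $e_i$ and the Cartan part. A \emph{$U$-module} is a finite-dimensional $*$-representation of type $1$. The simple ones are written $V_\lambda$, with highest weight vector $v_\lambda$. The matrix coefficients $\UU_W(\xi,\eta)\colon h\mapsto\langle\xi,h\eta\rangle$ span the dual Hopf $*$-algebra $A$, and form unitary matrices $\UU_W\in\End(W)\otimes A$.

Let $I\subseteq U$ be a left coideal $*$-subalgebra. If $W$ is a $U$-module and $\sigma$ an $I$-module, then $W\otimes\sigma$ is an $I$-module. We write $\sigma^I$ for the space of vectors on which $I$ acts by the counit $\varepsilon$. The orthogonal coideal $B=I^\perp$ is spanned by the $\UU_W(\xi,\eta)$ with $\xi\in W^I$, and $U$ acts on it by $h\rhd\UU_W(\xi,\eta)=\UU_W(\xi,h\eta)$. By \cite[Section 1]{DCDz}, the double $\mcD=\mcD(B,I)$ is the vector space $B\otimes I$ with the relations
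\begin{equation}\label{EqDouble}
hx=(h_{(1)}\rhd x)h_{(2)},\qquad h\in I,\ x\in B.
\end{equation}
Throughout this section we assume that
\begin{equation}\label{EqIwa}
I\cap(e_i^*+U^{\geq0})\neq\emptyset\quad\textrm{for all }i.
\end{equation}
This holds for the symmetric pair coideals used in \cite{DC24}, as one sees from their standard generators.

\begin{Def}
A \emph{$K$-type} is a finite-dimensional irreducible $*$-representation of $I$. A $\mcD$-module is \emph{$K$-finite} if it is a direct sum of $K$-types,
\[
H=\bigoplus_\sigma\sigma\otimes H_\sigma,\qquad H_\sigma=\Hom_I(\sigma,H),
\]
and \emph{admissible} if in addition all $H_\sigma$ are finite-dimensional. A \emph{$*$-representation} is a $K$-finite module with an invariant inner product for which the $H_\sigma$ are complete and $B$ acts by bounded operators. It is \emph{irreducible} if it has no non-trivial submodule with closed multiplicity spaces.
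\end{Def}

The next lemma is a form of the quantum Iwasawa decomposition, compare \cite{Let99,KM26}.

\begin{Lem}\label{LemCyc}
For every $I$-module $\sigma$, the space $v_\lambda\otimes\sigma$ generates the $I$-module $V_\lambda\otimes\sigma$. In particular, no non-zero vector of $V_\lambda^I$ is orthogonal to $v_\lambda$, and $\dim V_\lambda^I\leq1$.
\end{Lem}

\begin{proof}
Choose $h_i\in I\cap(e_i^*+U^{\geq0})$. Then $\Delta(h_i)-e_i^*\otimes1$ lies in $(U^{\geq0}\otimes U)\cap(U\otimes I)=U^{\geq0}\otimes I$. Let $V^{(l)}$ be the span of the weight vectors at most $l$ simple roots below $\lambda$. On $V^{(l)}\otimes\sigma$, the element $h_i$ acts as $e_i^*\otimes1$ modulo $V^{(l)}\otimes\sigma$. The first claim follows by induction on $l$. An invariant vector orthogonal to $v_\lambda$ is orthogonal to $Iv_\lambda=V_\lambda$.
\end{proof}

For a $K$-type $\sigma$, the $K$-finite module $\mcD\otimes_I\sigma=B\otimes\sigma$ represents the exact functor $H\mapsto H_\sigma$. The natural endomorphisms of this functor therefore form the algebra
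\[
\mcA_\sigma=\End_{\mcD}(B\otimes\sigma)^{\mathrm{op}}=\Hom_I(\sigma,B\otimes\sigma).
\]
Any $\mcA_\sigma$-submodule of $H_\sigma$ is the multiplicity space of the $\mcD$-submodule that it generates. Hence if $H$ is simple and $H_\sigma\neq0$, then $H_\sigma$ is simple, and $H$ is a subquotient of $H'$ as soon as $H_\sigma$ is a subquotient of $H'_\sigma$.

Let $\T$ be the complex maximal torus. Each $z\in\T$ defines a character $\ev_z\colon\UU_W(\xi,\eta)\mapsto\langle\xi,z\eta\rangle$ of $B$.

\begin{Def}
The \emph{principal series} $P(z)$ is the sum of all $K$-types in the coinduced $\mcD$-module $\Hom_B(\mcD,\C_{\ev_z})\cong\Hom_{\C}(I,\C)$.
\end{Def}

This is a $\mcD$-submodule by \eqref{EqDouble}. Evaluation at $1$ is a $B$-linear map $P(z)\rightarrow\C_{\ev_z}$, and identifies $P(z)_\sigma$ with $\sigma^*$. An element $\alpha\in\mcA_\sigma$ then acts by the transpose of $(\ev_z\otimes\id)\alpha$, which is a Laurent polynomial in $z$.

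\begin{Prop}\label{PropFaith}
The resulting homomorphism $\mcA_\sigma\rightarrow\End(\sigma^*)\otimes\C[\T]$ is injective.
\end{Prop}

\begin{proof}
We have $B\cong\bigoplus V_\lambda$ through $\eta\mapsto\UU_{V_\lambda}(\xi_\lambda,\eta)$, where $\lambda$ runs over the weights with $V_\lambda^I=\C\xi_\lambda\neq0$. Write $0\neq\alpha=\sum\alpha_\lambda$ with $\alpha_\lambda\in\Hom_I(\sigma,V_\lambda\otimes\sigma)$, and take $\lambda$ maximal in the dominance order with $\alpha_\lambda\neq0$. With $v_\lambda$ a unit vector, the coefficient of $z^\lambda$ in $(\ev_z\otimes\id)\alpha$ is
\[
\langle\xi_\lambda,v_\lambda\rangle\,(v_\lambda^*\otimes\id)\alpha_\lambda.
\]
Both factors are non-zero by Lemma \ref{LemCyc}, since a non-zero submodule cannot be orthogonal to a generating subspace.
\end{proof}

We can now use the polynomial identity argument of Godement \cite{God52}. For complex quantum groups, admissibility was known, see \cite{Ara18,VY20}.

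\begin{Theorem}\label{TheoAdm}
Let $H$ be a simple $K$-finite module or an irreducible $*$-representation. Then
\[
\dim H_\sigma\leq\dim\sigma\quad\textrm{for every $K$-type }\sigma.
\]
Hence the irreducible $*$-representations are exactly the unitarizable simple $K$-finite modules, and all C$^*$-algebras $C_q^*(G)$ of \cite{DC24} are of type I.
\end{Theorem}

\begin{proof}
Put $l=\dim\sigma$. By Proposition \ref{PropFaith} and the Amitsur--Levitzki theorem, $\mcA_\sigma$ satisfies the standard identity of degree $2l$. This identity fails in $M_{l+1}(\C)$.

If $H$ is simple and $H_\sigma\neq0$, then $H_\sigma$ is a simple module over an algebra of countable dimension, so it has only scalar endomorphisms. The Jacobson density theorem gives $\dim H_\sigma\leq l$.

Let $H$ be an irreducible $*$-representation, and let $W\subseteq B$ be a $U$-submodule. Compressing the action of $W$ to $\sigma\otimes H_\sigma$ gives the map
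\[
\sum_j\alpha_j^*\otimes\pi(\alpha_j)\colon(W\otimes\sigma)\otimes H_\sigma\rightarrow\sigma\otimes H_\sigma.
\]
Here the $\alpha_j$ form a basis of $\Hom_I(\sigma,W\otimes\sigma)$ consisting of isometries with orthogonal ranges, and $\pi$ is the action of $\mcA_\sigma$. So $\pi(\mcA_\sigma)$ is spanned by the slices of the compressions of elements of $B$, and is a $*$-algebra of bounded operators. It acts irreducibly on $H_\sigma$. By the Kaplansky density theorem, the standard identity passes to all bounded operators on $H_\sigma$, and again $\dim H_\sigma\leq l$.

Finally, $C_q^*(G)$ is generated by products of elements of $B$ with matrix units of $K$-types. These have finite rank in every irreducible representation.
\end{proof}

\section{The coideal $*$-algebras $U_q(\mfu(r,s)_a)$}

\subsection{The coideal $I_a$}

Fix $r\geq s\geq1$, and put $N=r+s$ and $p=q^{-1}=e^\hbar$. The letter $j$ is reserved for indices $1\leq j\leq s$, and $j'=N+1-j$. The indices $s<i\leq r$ are called \emph{middle}.

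Let $U=U_q(\mfu(N))$, with Cartan generators $K_i$ and $k_i=K_iK_{i+1}^{-1}$. Its vector representation $(V,\pi)$ has an orthonormal basis $v_1,\ldots,v_N$, with $K_iv_l=q^{\delta_{il}}v_l$ and $\pi(e_i)=q^{1/2}e_{i,i+1}$. The operator
\[
T(v_i\otimes v_l)=\begin{cases}v_l\otimes v_i& i<l,\\ p\,v_i\otimes v_i&i=l,\\ v_l\otimes v_i+(p-p^{-1})v_i\otimes v_l&i>l\end{cases}
\]
is self-adjoint and $U$-linear. We write $T_i$ for $T$ in the legs $i,i+1$. The joint $(-p^{-1})$-eigenspace of the $T_i$ in $V^{\otimes N}$ is the one-dimensional module $\Det$, and the flip $\Det\otimes W\rightarrow W\otimes\Det$ is $U$-linear.

For $a\in\R$, define a self-adjoint matrix $L=L_a$ by
\[
Lv_j=v_{j'},\qquad Lv_{j'}=v_j+(p^a-p^{-a})v_{j'},\qquad Lv_i=p^av_i\quad(i\textrm{ middle}).
\]
This is the usual solution of the reflection equation for quantum Grassmannians \cite{NDS97}:
\begin{equation}\label{EqRE}
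(L-p^a)(L+p^{-a})=0,\qquad(1\otimes L)T(1\otimes L)T=T(1\otimes L)T(1\otimes L).
\end{equation}
We also use the upper triangular matrix of $L$-functionals $\ell_{il}\in U^{\geq0}$, see \cite{KS97}. They are given by $\ell_{ii}=K_i$, $\ell_{i,i+1}=(q-q^{-1})q^{-1/2}K_{i+1}e_i$ and iterated commutators, and they satisfy
\[
\Delta(\ell_{il})=\sum_u\ell_{iu}\otimes\ell_{ul},\qquad\pi(\ell_{il})=(q-q^{-1})e_{il}\quad(i<l).
\]
Let $U_q(\mfm)$ be the Hopf $*$-subalgebra generated by the $(K_jK_{j'})^{\pm1}$ and by the copy of $U_q(\mfu(r-s))$ on the middle indices.

\begin{Def}
We let $I_a$ be the algebra generated by $U_q(\mfm)$ and the elements
\[
x_{il}=x_{il}^a=\sum_{u,w}\ell_{iu}^*\,(L_a^{-1})_{uw}\,\ell_{lw}.
\]
\end{Def}

This is the $L$-operator form of the symmetric pair coideal for $\mfu(r)\oplus\mfu(s)$, compare \cite{NDS97,Let99,JM11}.

\begin{Lem}\label{LemCoid}
The algebra $I_a$ is a left coideal $*$-subalgebra satisfying \eqref{EqIwa}, and $\pi(I_a)$ commutes with $L_a$.
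\end{Lem}

\begin{proof}
We have $x_{il}^*=x_{li}$ and
\begin{equation}\label{EqCopx}
\Delta(x_{il})=\sum_{u,w}\ell_{iu}^*\ell_{lw}\otimes x_{uw},
\end{equation}
so $I_a$ is a left coideal $*$-subalgebra. The operator $\sum e_{li}\otimes\pi(\ell_{il})$, followed by the flip, equals $T^{-1}$. Hence $\sum e_{il}\otimes\pi(x_{il})=(T(1\otimes L)T)^{-1}$, which commutes with $1\otimes L$ by \eqref{EqRE}. Clearly $\pi(U_q(\mfm))$ commutes with $L$.

Modulo $U^{\geq0}$ we have, for $j<s$ and $l$ middle,
\[
x_{j,(j+1)'}\equiv\ell_{j,j+1}^*K_{(j+1)'},\qquad x_{(j+1)',j}\equiv\ell_{(j+1)',j'}^*K_j,
\]
\[
x_{r,s}\equiv\ell_{r,r+1}^*K_s,\qquad x_{s,l}\equiv p^{-a}\sum_{u\ \mathrm{middle}}\ell_{su}^*\ell_{lu}.
\]
The triangular matrix $(\ell_{lu})_{u,l}$ with middle indices is invertible over $U_q(\mfm)\cap U^{\geq0}$. So for $r>s$, the algebra $I_a$ also contains an element congruent to $\ell_{s,s+1}^*$. In each case we get a non-zero multiple of some $e_i^*$ times a group-like element of $U_q(\mfm)$. The remaining $e_i^*$ lie in $U_q(\mfm)$.
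\end{proof}

\subsection{Schur duality}

For $c\in\R$, define $J_c\in\End(V)$ by
\[
J_cv_{j'}=p^{j'-j}v_j,\qquad J_cv_j=p^{j-j'}v_{j'}+(p^c-p^{-c})v_j,\qquad J_cv_i=p^cv_i\quad(i\textrm{ middle}).
\]
It is obtained from $L_c$ by reversing the basis and conjugating with a diagonal matrix. So it satisfies \eqref{EqRE} with parameter $c$, in the first leg instead of the second.

\begin{Lem}\label{LemJ}
For every $I_a$-module $\sigma$, the operator $J_{r-s-a}\otimes1$ preserves $(V\otimes\sigma)^{I_a}$.
\end{Lem}

\begin{proof}
For $\xi$ invariant, $g(v)=T_1(L_av\otimes\xi)$ defines an $I_a$-linear map $V\rightarrow V\otimes V\otimes\sigma$. Its quantum trace over the first leg is formed with $U$-linear maps $\C\rightarrow V^*\otimes V\rightarrow\C$, so it is again an invariant vector. This vector is $(\Tr_1(T(L_aQ\otimes1))\otimes1)\xi$, where $Q=\mathrm{diag}(p^{2i})$. For any matrix $C$, the matrix $\Tr_1(T(C\otimes1))$ has the same off-diagonal entries as $C$, and has diagonal entries $pC_{ll}+(p-p^{-1})\sum_{i>l}C_{ii}$. Summing the geometric series, we find
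\[
\Tr_1(T(L_aQ\otimes1))=(p^a-p^{-a})p^{2N+1}+p^{N+1}J_{r-s-a}.\qedhere
\]
\end{proof}

Finite Hecke algebras of types A and B with parameters $e^\hbar,e^{c\hbar}$ are semisimple for all real $\hbar$. By Tits deformation, their simple modules are labelled by those of the Weyl group, and multiplicities are constant in a continuous family of modules. We call this \emph{rigidity}.

The following duality is known in various forms \cite{BW18,HW26}. We include a short proof.

\begin{Prop}\label{PropSchur}
Let $n\geq1$.
\begin{enumerate}
\item The algebra $\End_{I_a}(V^{\otimes n})$ is generated by $T_1,\ldots,T_{n-1}$ and $L_a$ in the last leg.
\item For $\sigma$ running over the $K$-types, the non-zero spaces $(V^{\otimes n}\otimes\sigma)^{I_a}$ are simple and pairwise non-isomorphic modules for the algebra generated by $T_1,\ldots,T_{n-1}$ and $J_{r-s-a}$ in the first leg.
\end{enumerate}
\end{Prop}

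\begin{proof}
If $V_\lambda^{I_a}\neq0$, Lemma \ref{LemCyc} shows that the simple module $U_q(\mfm)v_\lambda$ is trivial. Hence $\lambda_{j'}=-\lambda_j$, and $\lambda_i=0$ for $i$ middle. By the Cartan--Helgason theorem, such a weight is spherical for the classical subgroup $K=GL_r\times GL_s$. Decomposing $W^*\otimes W$, we see that $\dim\End_{I_a}(W)$ is at most the classical dimension $\dim\End_K(W)$.

At $\hbar=0$, the two algebras in the statement both equal $\End_K(V^{\otimes n})$, by classical Schur--Weyl duality. By rigidity, their dimension does not depend on $\hbar$. This proves (1). For (2), use $(V^{\otimes n}\otimes\sigma)^{I_a}=\Hom_{I_a}((V^{\otimes n})^*,\sigma)$. By Lemma \ref{LemJ}, the transpose of the second algebra lies in $\End_{I_a}((V^{\otimes n})^*)$. The dimension count gives equality.
\end{proof}

\subsection{The coideal $*$-algebra $U_q(\mfu(r,s)_a)$}

\begin{Def}
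We put $B=I_a^\perp$ and $U_q(\mfu(r,s)_a)=\mcD=\mcD(B,I_a)$. We write $E=\UU_V^*(L_a\otimes1)\UU_V$.
\end{Def}

\begin{Lem}\label{LemE}
The matrix $E$ is self-adjoint and satisfies \eqref{EqRE}. Its entries generate $B$. For every $\mcD$-module $H$, it acts $I_a$-linearly on $V\otimes H$.
\end{Lem}

\begin{proof}
For $f\in\End_{I_a}(W)$, put $\tilde f=\UU_W^*(f\otimes1)\UU_W$. For $h\in I_a$ we have $S(h_{(1)})fh_{(2)}=\varepsilon(h)f$, so $\tilde f$ has entries in $B$. Since $h\rhd\tilde f=S(h_{(1)})\tilde fh_{(2)}$ for $h\in U$, relation \eqref{EqDouble} shows that $\tilde f$ is $I_a$-linear on $W\otimes H$. For $W=V^{\otimes n}$, the $*$-homomorphism $f\mapsto\tilde f$ fixes the $T_i$ and sends $L_a$ to $E$ in the last leg. This gives the relations.

If $V_\lambda^{I_a}\neq0$, then $\sum\lambda_i=0$, so $V_\lambda$ embeds in some $W=\Det^{-m}\otimes V^{\otimes mN}$. Let $\xi\in W^{I_a}$, and let $\xi_0\in W$ be a non-zero $U$-invariant vector. The rank one operator $f=\xi_0\xi^*$ lies in $\End_{I_a}(W)=\End_{I_a}(V^{\otimes mN})$. By Proposition \ref{PropSchur}(1), the entries of $\tilde f=\xi_0\xi^*\UU_W$ are polynomials in those of $E$. Hence so are the $\UU_W(\xi,\eta)$.
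\end{proof}

As in \cite{DCDz}, we impose an integrality condition, and we allow a twist in it in order to include covering groups. Fix $b\in\R$ and a $*$-character $\chi$ of $I_a$ such that $\chi(x_{il})=(L_b^{-1})_{il}$. The main case is $b=a$ and $\chi=\varepsilon$, which gives the representations of the quantum group itself in the sense of \cite{DC24}. For $N=2$, every real $b$ occurs, see Remark \ref{RemSL2}.

\begin{Def}
A $K$-type is \emph{$\chi$-integral of degree $d$} if it occurs in some $V_\lambda\otimes\C_\chi$ with $\sum\lambda_i=d$. A $K$-finite module is $\chi$-integral (of degree $d$) if all its $K$-types are.
\end{Def}

By \eqref{EqCopx}, the $*$-homomorphism $\psi=(\id\otimes\chi)\Delta$ sends $x^a_{il}$ to $x^b_{il}$. It maps $I_a$ onto $I_b$, and $\Delta\psi=(\id\otimes\psi)\Delta$. So $I_a$ acts through $I_b$ on a $\chi$-integral module $H$, and on every $W\otimes H$. The degree is detected by $K_1\cdots K_N\in I_b$. As $B$ has degree zero, every $\chi$-integral module is a direct sum of submodules of fixed degree.

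\section{Representation theory of $U_q(\mfu(r,s)_a)$}

We keep $a,b,\chi$ fixed, and put
\[
\beta=r-s-b,\qquad\theta_+=a-b,\qquad\theta_-=r-s-a-b.
\]

\subsection{Affine and graded Hecke algebras}

For $n\geq2$, let $\mcH_n$ be the $*$-algebra with self-adjoint generators $T_0,\ldots,T_n$, the braid relations of affine type $C_n$, and the relations $(T_i-p_i)(T_i+p_i^{-1})=0$. Here $p_0=p^\beta$, $p_n=p^a$, and $p_i=p$ otherwise. Let $\mcH_n^f$ be the subalgebra generated by $T_0,\ldots,T_{n-1}$, and put
\[
X_i=T_i^{-1}\cdots T_{n-1}^{-1}T_nT_{n-1}\cdots T_1T_0T_1\cdots T_{i-1},\qquad\textrm{so that }X_{i+1}=T_iX_iT_i.
\]
Let $\mcW$ be the Weyl group of type $B_n$, in which $s_0$ inverts $X_1$ and $s_i$ swaps $X_i$ and $X_{i+1}$. We recall the following facts from \cite{Lus89}. The $X_i$ commute, and $\mcH_n=\mcH^f_n\otimes\C[X^{\pm1}]$. The algebra $\mcH_n$ is a finitely generated module over its centre $\C[X^{\pm1}]^{\mcW}$. It embeds in $\C(X)\rtimes\mcW$ by
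\begin{equation}\label{EqDL}
T_i=-p_i^{-1}+c_i(1-s_i)\qquad(0\leq i<n),
\end{equation}
where
\[
c_0=\frac{p^\beta X_1+p^a-p^{-a}-p^{-\beta}X_1^{-1}}{X_1-X_1^{-1}},\qquad c_i=\frac{pX_{i+1}-p^{-1}X_i}{X_{i+1}-X_i}.
\]
The longest element $T_{w_0}$ is central in $\mcH_n^f$. It is the product of the elements $T_{i-1}\cdots T_0\cdots T_{i-1}$, and those with $i<n$ commute with $X_n$. It follows that $X_i^*=T_{w_0}X_iT_{w_0}^{-1}$, first for $i=n$ and then for all $i$.

Now substitute $X_i=\kappa_ie^{2\hbar y_i}$ with $(\kappa_i,y_i)\in\{\pm1\}\times\C$. The group $\mcW$ permutes these pairs and changes the signs of the $y_i$. With $\delta=y_{i+1}-y_i$, we have for $i\geq1$
\[
c_i=\frac{\sinh\hbar(\delta+1)}{\sinh\hbar\delta}\quad\textrm{if }\kappa_i=\kappa_{i+1},\qquad c_i=\frac{\cosh\hbar(\delta+1)}{\cosh\hbar\delta}\quad\textrm{if }\kappa_i\neq\kappa_{i+1},
\]
while
\[
c_0=\frac{\sinh\hbar(y_1+\frac{\beta+\kappa_1a}{2})}{\sinh\hbar y_1}\cdot\frac{\cosh\hbar(y_1+\frac{\beta-\kappa_1a}{2})}{\cosh\hbar y_1}.
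\]
Let $c_i^0$ be the limit of $c_i$ for $\hbar\rightarrow0$. The \emph{graded Hecke algebra} $\HH_n$ is generated by $\C[\mcW]$, with simple reflections written $t_i$, and by the polynomial functions $f$ on $(\{\pm1\}\times\C)^n$, with relations
\begin{equation}\label{EqCross}
t_if-s_i(f)t_i=(c_i^0-1)(f-s_i(f)).
\end{equation}
It suffices to impose these for the coordinate functions. Those with non-zero right hand side amount to
\begin{equation}\label{EqGraded}
y_{i+1}=t_iy_it_i+\tfrac12(1+\kappa_i\kappa_{i+1})t_i,\qquad t_0y_1+y_1t_0=\beta+\kappa_1a.
\end{equation}
The $t_i$ and $\kappa_i$ generate a finite-dimensional subalgebra $\HH_n^f$. We declare them self-adjoint, and put $y_i^*=t_{w_0}y_it_{w_0}$.

Consider the set
\[
\mcS=\{(1,y)\mid|\Imm y|<\tfrac{\pi}{2\hbar}\}\cup\{(-1,y)\mid y\in\R\}.
\]
The map $(\kappa,y)\mapsto\kappa e^{2\hbar y}$ is a bijection $\mcS\rightarrow\C^\times$. By the formulas above, $g_i=c_i/c_i^0$ is holomorphic and non-zero near every point of $\mcS^n$. This remains true, with $\mcS$ fixed, if $\hbar$ is replaced by any $\hbar'\in[0,\hbar]$. The $g_i$ depend analytically on $\hbar'$, and equal $1$ at $\hbar'=0$.

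The next proposition is the case we need of Lusztig's reduction \cite{Lus89} and of its compatibility with unitarity, compare \cite{BM93,BC13,Sol12}. We give a proof valid for all real parameters.

\begin{Prop}\label{PropLus}
Let $M$ be a finite-dimensional $\HH_n$-module on which the $(\kappa_i,y_i)$ have joint spectrum in $\mcS^n$. Then
\begin{equation}\label{EqLambda}
X_i=\kappa_ie^{2\hbar y_i},\qquad T_i+p_i^{-1}=g_i\,(t_i+1)\quad(0\leq i<n)
\end{equation}
define an $\mcH_n$-module $\Lambda M$ on the same vector space. The functor $\Lambda$ changes neither the submodules nor the intertwiners, and $M$ is unitarizable if and only if $\Lambda M$ is.
\end{Prop}

\begin{proof}
Choose a finite subset of $\mcS^n$ which contains the spectrum and is stable under $\mcW$ and complex conjugation. Let $\mcO$ and $\mathcal{M}$ be the rings of holomorphic and meromorphic germs along it. The elements \eqref{EqDL} and the $X_i$ satisfy the relations of $\mcH_n$ in $\mathcal{M}\rtimes\mcW$. Letting $\hbar\rightarrow0$, we see that the $t_i=-1+c_i^0(1-s_i)$ satisfy the Coxeter relations. They also satisfy \eqref{EqCross} for $f\in\mcO$. By triangularity, the $t_w$ are independent over $\mcO$. So $\HH^{\mcO}=\bigoplus_w\mcO t_w$ is the universal algebra with these relations.

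The ring $\mcO$ acts on $M$ by Taylor expansion. On $M$, both sides of \eqref{EqCross} depend only on a finite jet of $f$, so $M$ is an $\HH^{\mcO}$-module. As \eqref{EqLambda} holds in $\HH^{\mcO}$, we obtain $\Lambda M$. Conversely, $\kappa_i$ and $y_i$ act on $M$ as polynomials in $X_i$, and $g_i$ is invertible. So $\HH_n$ and $\mcH_n$ have the same image in $\End(M)$. Applied to direct sums, this also gives the statement on intertwiners.

Let $\dagger$ be the antilinear anti-involution of $\mathcal{M}\rtimes\mcW$ with $w^\dagger=w^{-1}$ and $f^\dagger(\kappa,y)=\overline{f(\kappa,\bar y)}$. Extend the $c_i$ equivariantly to functions $c_\alpha$ indexed by the roots, and put $C_\hbar=\prod_{\alpha>0}c_\alpha$. Since $s_i(C_\hbar)/C_\hbar=s_i(c_i)/c_i$, the map $\bullet_\hbar=\Ad(C_\hbar)\circ\dagger$ fixes $T_0,\ldots,T_{n-1}$ and the $X_i$. Hence $*=\Ad(T_{w_0})\circ\bullet_\hbar$ on $\mcH_n$. Likewise $*=\Ad(t_{w_0})\circ\bullet_0$ on $\HH_n$. Moreover $\bullet_\hbar=\Ad(g)\circ\bullet_0$, where $g=C_\hbar/C_0$ is a unit of $\mcO$ with $g^\dagger=g$. It follows that
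\[
\langle\xi,\eta\rangle_\hbar=\langle t_{w_0}\,g^{-1}\,T_{w_0}^{-1}\xi,\eta\rangle_0
\]
is a bijection from the non-degenerate invariant Hermitian forms on $M$ to those on $\Lambda M$. Replacing $\hbar$ by $\hbar'\in[0,\hbar]$, we join the two forms by a continuous path of non-degenerate Hermitian forms. So they have the same signature.
\end{proof}

For an $\mcH_{n+N}$-module $M$, let $\Alt M$ be the joint kernel of the $T_i+p^{-1}$ with $n<i<n+N$. It is an $\mcH_n$-module through $T_0,\ldots,T_{n-1},X_1,\ldots,X_n$. For $\HH_{n+N}$ we use the $t_i+1$ in the same way. These functors are given by an idempotent of the finite subalgebra, so they are exact. By \eqref{EqLambda},
\begin{equation}\label{EqAltLambda}
\Alt\circ\Lambda=\Lambda\circ\Alt.
\end{equation}

\subsection{Towers of Hecke modules}

Choose signs $\omega_1,\ldots,\omega_s$, of which exactly $k$ are negative. Define commuting involutions of $V$ by
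\[
\kappa v_j=\omega_jv_j,\quad\kappa v_{j'}=\omega_jv_{j'},\qquad\gamma v_j=v_{j'},\quad\gamma v_{j'}=v_j,
\]
both being the identity on the middle vectors. Let $V_\pm$ be the eigenspaces of $\kappa$, and put $\mfg_k=\mathfrak{gl}(V_+)\oplus\mathfrak{gl}(V_-)$. The $*$-structure $x\mapsto\gamma\bar x^{\mathrm t}\gamma$ defines the real form $\mfu(r-k,s-k)\oplus\mfu(k,k)$. Let
\[
K_{(k)}=GL_{r-k}\times GL_{s-k}\times GL_k\times GL_k
\]
be the centralizer of $\kappa$ and $\gamma$, with Lie algebra $\mfk_k$. Different signs with the same $k$ give data which are conjugate under a permutation matrix, and we identify them. Define characters of $\mfk_k$ by
\[
\chi_m(x)=m\Tr(x)+\sum_\pm\theta_\pm\Tr\big(x|_{V_\pm\cap\ker(\gamma+1)}\big).
\]

Fix $d\in\Z$. A \emph{quantum module} will be a $\chi$-integral $\mcD$-module of degree $d$. A \emph{classical module} will be a $\mfg_k$-module which is a direct sum of $\mfk_k$-modules $\tau\otimes\chi_0$, with $\tau$ an irreducible rational representation of $K_{(k)}$ of total degree $d$. We call these summands $K$-types as well. Simple classical modules are admissible \cite[Chapter 9]{Dix}, and have the form $H_+\boxtimes H_-$.

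From now on $n=mN-d$, with $m$ any integer for which $n\geq2$.

\begin{Def}
For a quantum module $H$, put
\[
F_m(H)=(\Det^{-m}\otimes V^{\otimes n}\otimes H)^{I_b}.
\]
Let $T_0$ act by $J_\beta$ in the first leg of $V^{\otimes n}$, let $T_1,\ldots,T_{n-1}$ act as before, and let $T_n$ act by $E$ on the last leg and $H$.

For a classical module $H$, let $F_m(H)$ be the subspace of $V^{\otimes n}\otimes H$ on which $\mfk_k$ acts by $\chi_m$. Let $t_0$ act by $\gamma$ in the first leg, the other $t_i$ by flips, and $\kappa_i$ by $\kappa$ in leg $i$. With $\Omega=\sum_{e_{uw}\in\mfg_k}e_{uw}\otimes e_{wu}$, put
\[
y_i=\mu_{\kappa_i}-\Omega_{iH}-\sum_{l>i}\Omega_{il},\qquad\mu_\pm=m+\tfrac12(\theta_\pm-\dim V_\pm).
\]
\end{Def}

The spaces $F_m(\sigma)$ are defined in the same way for a single $K$-type, and
\begin{equation}\label{EqDecomp}
F_m(H)=\bigoplus_\sigma F_m(\sigma)\otimes H_\sigma.
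\end{equation}
In particular, $F_m$ is exact. For fixed $m$, only finitely many $F_m(\sigma)$ are non-zero. They are simple and pairwise non-isomorphic over the finite subalgebra, by Proposition \ref{PropSchur}(2) or by Schur--Weyl duality for $K_{(k)}$. For fixed $\sigma$ of degree $d$, we have $F_m(\sigma)\neq0$ for large $m$, because a rational representation becomes polynomial after twisting by a high power of the determinant.

\begin{Lem}\label{LemTower}
The above operators make $F_m(H)$ a module over $\mcH_n$, respectively $\HH_n$. Invariant sesquilinear pairings of modules induce invariant pairings of their images. There are isomorphisms $\Alt F_{m+1}(H)\cong F_m(H)$ which respect \eqref{EqDecomp}.
\end{Lem}

\begin{proof}
In the quantum case, the action is well-defined by Lemmas \ref{LemJ} and \ref{LemE}. The operators $T_1,\ldots,T_n$ are clearly self-adjoint. For $T_0$, decompose $\Det^{-m}\otimes V^{\otimes n-1}\otimes H$ into its mutually orthogonal isotypic components. On the corresponding summands of $F_m(H)$, the operator $T_0$ acts by real scalars, by Proposition \ref{PropSchur}(2) with $n=1$.

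We have $\Alt F_{m+1}(H)=(\Det^{-m-1}\otimes V^{\otimes n}\otimes\Det\otimes H)^{I_b}\cong F_m(H)$, and this identification respects $T_0,\ldots,T_{n-1}$. The operator $T_{n+N-1}\cdots T_n$ restricts to a non-zero multiple of the flip $V\otimes\Det\rightarrow\Det\otimes V$. So the identification also respects $X_n$, and hence $X_1,\ldots,X_n$.

In the classical case we follow \cite{EFM09,CT11}. The relations other than the second one in \eqref{EqGraded} follow at once from the invariance of $\Omega$ and from $\Omega_{i,i+1}=\frac12(1+\kappa_i\kappa_{i+1})t_i$. Further,
\[
t_0y_1+y_1t_0=2t_0(\mu_{\kappa_1}-\Omega'),
\]
where $\Omega'$ is the $\mfk_k$-part of $\Omega$, acting between the first leg and all the others. Let $V'$ be a joint eigenspace of $\kappa$ and $\gamma$, with $\chi_m=c\Tr$ on $\mathfrak{gl}(V')$. On vectors of $F_m(H)$ with first leg in $V'$, we have $\Omega'=c-\dim V'$. So the right hand side is $\theta_++r-s=\beta+a$ if $\kappa_1=1$, and $\theta_-=\beta-a$ if $\kappa_1=-1$.

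The statement on pairings follows from $t_{w_0}=\gamma^{\otimes n}$ and $\Omega_{iH}^*=\gamma_i\Omega_{iH}\gamma_i$. Finally, inserting $\Det$ in the last $N$ legs increases both $\mu_\pm$ and $\sum_{l>i}\Omega_{il}$ by $1$, and so leaves $y_1,\ldots,y_n$ unchanged.
\end{proof}

\begin{Prop}\label{PropTower}
Let $H,H'$ be simple modules, both quantum, or both classical for the same $k$.
\begin{enumerate}
\item If $F_{m_0}(H)\neq0$, then for all large $m$ exactly one composition factor of $F_m(H)$, counted with multiplicity, is not killed by $\Alt^{m-m_0}$.
\item If $F_m(H)\cong F_m(H')$ for all $m$, then $H\cong H'$.
\item The module $H$ is unitarizable if and only if all $F_m(H)$ are.
\end{enumerate}
\end{Prop}

\begin{proof}
We treat the quantum case. For the classical case, replace $E$ by $\Omega_{nH}=\mu_{\kappa_n}-y_n$, whose entries span $\mfg_k$. For a finite set $\Sigma$ of $K$-types of degree $d$, let $F_m(H)_\Sigma$ be the corresponding part of \eqref{EqDecomp}. It is cut out by a self-adjoint idempotent $z_\Sigma\in\mcH_n^f$. We first prove:
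\begin{itemize}
\item[$(\ast)$] For large $m$, every operator on $F_m(H)_\Sigma$, extended by zero, is the action of an element of $\mcH_n$. If $H'\not\cong H$, this element can be chosen to act by zero on $F_m(H')$.
\end{itemize}

For each $K$-type $\rho$ of degree $d+1$, the matrix $E$ acts on
\[
\Hom_{I_b}(\rho,V\otimes H)=\bigoplus_\sigma\Hom_{I_b}(\rho,V\otimes\sigma)\otimes H_\sigma.
\]
Its matrix coefficients with respect to the first factors are maps $H_\sigma\rightarrow H_\tau$, natural in $H$, which we call \emph{elementary}. By Lemma \ref{LemE}, a family of subspaces of the $H_\sigma$ defines a submodule exactly when it is stable under the elementary maps. The analogous statement holds for intertwiners. By admissibility and the density theorem, every linear map $H_\sigma\rightarrow H_\tau$ is therefore a linear combination of products of elementary maps. If $H'\not\cong H$, the combination can be chosen to vanish on $H'_\sigma$. For $\sigma,\tau\in\Sigma$, finitely many products suffice.

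It remains to show that, for a given elementary map $u$ and large $m$, every $f\otimes u$ with $f\in\Hom(F_m(\sigma),F_m(\tau))$ is given by an element of $\mcH_n$ independent of $H$. Put $G(\rho)=(\Det^{-m}\otimes V^{\otimes n-1}\otimes\rho)^{I_b}$. Then
\[
F_m(\sigma)=\bigoplus_\rho G(\rho)\otimes\Hom_{I_b}(\rho,V\otimes\sigma),\qquad F_m(H)=\bigoplus_\rho G(\rho)\otimes\Hom_{I_b}(\rho,V\otimes H),
\]
and $T_n$ acts as $\bigoplus1\otimes E$. For large $m$ the relevant $G(\rho)$ is non-zero. Then $u$ is the coefficient of $T_n$ between a vector of $F_m(\sigma)$ and a functional on $F_m(\tau)$. Since $\mcH_n^f$ maps onto $\bigoplus_\sigma\End F_m(\sigma)$, we obtain $f\otimes u$ from $\mcH_n^fT_n\mcH_n^f$. This proves $(\ast)$, and (2) follows.

For (1), take $\Sigma=\{\sigma\mid F_{m_0}(\sigma)\neq0\}$. By Lemma \ref{LemTower}, we have $0\neq\Alt^{m-m_0}F_m(H)\subseteq F_m(H)_\Sigma$. So some composition factor survives $\Alt^{m-m_0}$, and any such factor survives $z_\Sigma$. By $(\ast)$, only one factor survives $z_\Sigma$.

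In (3), one direction is contained in Lemma \ref{LemTower}. Assume that all $F_m(H)$ are unitarizable, and let $H^h$ be the $K$-finite Hermitian dual of $H$. Then $F_m(H^h)$ is the Hermitian dual of $F_m(H)$, hence is isomorphic to it. By (2), $H$ has a non-degenerate invariant Hermitian form. Given $\Sigma$, choose $m$ as in $(\ast)$ with $F_m(\sigma)\neq0$ for $\sigma\in\Sigma$. The induced form on $F_m(H)_\Sigma$ is invariant under $z_\Sigma\mcH_nz_\Sigma$, which acts irreducibly and also has an invariant inner product. So the induced form is definite, and the form on $H$ is definite on $\bigoplus_{\sigma\in\Sigma}\sigma\otimes H_\sigma$. As $\Sigma$ is arbitrary, it is definite.
\end{proof}

\subsection{Principal series}

By Lemma \ref{LemE}, the character $\ev_z$ of $B$ depends only on the numbers $\zeta_j=p^{j'-j}z_j/z_{j'}$. We write $P(\zeta)$ for the largest quantum submodule of $P(z)$. Evaluation at $1$ identifies $F_m(P(\zeta))$ with $V^{\otimes n}$. Here $T_0,\ldots,T_{n-1}$ act as before, and $T_n$ acts by $z^{-1}L_az$ in the last leg. This is a spin chain representation, of the kind studied for $N=2$ in \cite{SV15}.

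Classically, we have the Iwasawa decomposition $\mfg_k=\mfk_k\oplus\mfa\oplus\mfn$. The space $\mfa$ is spanned by the $e_{j'j'}-e_{jj}$, and $\mfn$ by those $e_{uw}\in\mfg_k$ for which $u>w$ and $u,w$ are not both middle. Let $N_u$ be the number of $w$ with $e_{uw}\in\mfn$. For $\nu\in\C^s$, let $\varphi$ be the character of $\mfa\oplus\mfn$ which vanishes on $\mfn$ and satisfies
\[
\tfrac12\varphi(e_{j'j'}-e_{jj})=N_{j'}-\tfrac12(\dim V_{\omega_j}-1)-\nu_j.
\]
Let $P(\omega,\nu)$ be the largest classical submodule of the module coinduced from $\varphi$. It contains the minimal principal series with continuous parameter $\nu$ and $K$-types of the prescribed form. Every simple classical module is a subquotient of some $P(\omega,\nu)$. This is Harish-Chandra's subquotient theorem, in the algebraic form which also applies to covering groups \cite{Lep73}, \cite[Chapter 9]{Dix}. For a simple subquotient, the coordinates of the infinitesimal character with respect to the $e_{ii}$ have imaginary parts $\pm\Imm\nu_j$ at the places $j,j'$, and are real at the middle places.

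\begin{Prop}\label{PropPS}
Assume that $(\omega_j,\nu_j)\in\mcS$ for all $j$, and put $\zeta_j=\omega_je^{2\hbar\nu_j}$. Then $F_m(P(\omega,\nu))$ has spectrum in $\mcS^n$, and $\Lambda F_m(P(\omega,\nu))\cong F_m(P(\zeta))$.
\end{Prop}

\begin{proof}
Both modules have underlying space $V^{\otimes n}$. Let $\bn=(n_0,\ldots,n_s)$ have sum $n$. Let $V_\bn$ be the span of the basis tensors with $n_0$ middle indices and $n_j$ indices in $\{j,j'\}$. With $V_0$ the span of the middle vectors, put
\[
M_\bn=V_0^{\otimes n_0}\otimes v_{s'}^{\otimes n_s}\otimes\cdots\otimes v_{1'}^{\otimes n_1}\subseteq V_\bn.
\]
The legs are thus divided into a middle block and blocks labelled by $j$. Let $\mcH_\bn$ be generated by the $X_i^{\pm1}$, the $T_i$ inside the blocks, and $T_0$ if $n_0>0$. Then $\mcH_n$ is free over $\mcH_\bn$ of rank $2^{n-n_0}n!/(n_0!\cdots n_s!)$. So a module induced from $M_\bn$ has the same dimension as $V_\bn$.

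\emph{The quantum side.} On a basis tensor, $T_i$ swaps an increasing pair of indices. Up to a scalar, $T_0$ replaces an initial index $j'$ by $j$. These moves produce all of $V_\bn$ from $M_\bn$.

Let $i$ be the last leg of block $j$, and apply the factors of $X_i$ to $M_\bn$ one at a time. The vector $v_{j'}$ travels to the first leg and picks up $p^{n_j-1}$. It becomes $p^{j'-j}v_j$, travels to the last leg, turns back into $v_{j'}$ with a factor $z_j/z_{j'}$, and returns to leg $i$. Similarly, $T_{n_0}^{-1}\cdots T_{n-1}^{-1}T_nT_{n-1}\cdots T_{n_0}$ acts on $M_\bn$ by $p^a$ if $n_0>0$. Hence on $M_\bn$ we have
\begin{equation}\label{EqData}
\begin{gathered}
X_i=\zeta_jp^{n_j-1}\ \textrm{ at the last leg of block }j,\qquad T_i=p\ \textrm{ inside block }j,\\
T_0=p^\beta\quad\textrm{and}\quad X_1=p^{\beta+a}\quad\textrm{if }n_0>0.
\end{gathered}
\end{equation}
Together with the action of $T_1,\ldots,T_{n_0-1}$ on $V_0^{\otimes n_0}$, this determines an $\mcH_\bn$-module structure on $M_\bn$. By dimensions, $V_\bn$ is the induced module.

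\emph{The classical side.} Under evaluation at $1$, the action of $x\in\mfg_k$ on the leg $H=P(\omega,\nu)$ becomes an operator $R(x)$ on $V^{\otimes n}$. It equals $\chi_m(x)-\sum_lx_l$ for $x\in\mfk_k$, and $\varphi(x)$ for $x\in\mfa\oplus\mfn$. We compute $\Omega_{iH}=\sum(e_{uw})_iR(e_{wu})$ on a basis tensor of $M_\bn$, where $i$ is the last leg of its block and carries the index $f$.

The terms with $e_{wu}\in\mfn$ vanish. If $e_{uw}\in\mfn$, then $\gamma e_{wu}\gamma\in\mfn$, so $R(e_{wu})=R(e_{wu}+\gamma e_{wu}\gamma)$, with argument in $\mfk_k$. Since no index $\leq s$ occurs in $M_\bn$, neither $\chi_m$ nor $\gamma e_{wu}\gamma$ contributes. These terms therefore add up to $-N_f-\sum_{l>i}\Omega_{il}$. The remaining terms have $u=w$, or $u,w$ both middle. They add up to
\[
m+\tfrac12(\theta_{\omega_j}-n_j)+\tfrac12\varphi(e_{j'j'}-e_{jj})\quad\textrm{if }f=j',\qquad m-(r-s)-\sum_{l<i}\Omega_{li}\quad\textrm{if $f$ is middle}.
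\]
In the two cases we obtain
\[
y_i=\nu_j+\tfrac12(n_j-1),\qquad y_{n_0}=\tfrac12(\beta+a)+\sum_{l<n_0}\Omega_{ln_0}.
\]
By \eqref{EqGraded}, $M_\bn$ is stable under all $y_i$. On block $j$ they are scalars in $\nu_j+\R$. On the middle block they have real spectrum, and $y_1=\frac12(\beta+a)$. As $M_\bn$ generates $V_\bn$ under $\mcW$, the spectrum of $V_\bn$ lies in $\mcS^n$.

\emph{Comparison.} Inside block $j$ we have $t_i=1$ on $M_\bn$. By \eqref{EqLambda}, $T_i+p^{-1}$ is a non-zero scalar on $\Lambda M_\bn$, so $T_i=p$. In the same way $T_0=p^\beta$ if $n_0>0$. Thus \eqref{EqData} holds on $\Lambda M_\bn$. The two actions of $T_1,\ldots,T_{n_0-1}$ both deform the permutation action on $V_0^{\otimes n_0}$, so they are isomorphic by rigidity. Hence the two $\mcH_\bn$-modules are isomorphic. Finally, $\Lambda V_\bn$ is generated by $\Lambda M_\bn$, so by dimensions it is induced from it.
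\end{proof}

\begin{Prop}\label{PropSubq}
Every simple quantum module $H$ is a subquotient of some $P(\zeta)$.
\end{Prop}

\begin{proof}
Choose $\sigma$ with $H_\sigma\neq0$, and put $\mathcal{R}=\C[\zeta_1^{\pm1},\ldots,\zeta_s^{\pm1}]$. By Proposition \ref{PropFaith}, $\mcA_\sigma$ acts faithfully and $\mathcal{R}$-linearly on $\mcV=\sigma^*\otimes\mathcal{R}$, with fibres $P(\zeta)_\sigma$. So $\mcA_\sigma$ embeds as a left module in a finite sum of copies of $\mcV$. Hence the simple module $H_\sigma$ is a subquotient $\mcV_1/\mcV_2$ of $\mcV$.

Take $m$ large. The centre $Z$ of $\mcH_n$ commutes with $\mcH_n^f$, so it acts naturally on the multiplicity spaces in \eqref{EqDecomp}. This gives a homomorphism $Z\rightarrow\mcA_\sigma$. We claim that $\mcV$ is finitely generated over $Z$. Invariance under $K_jK_{j'}\in I_b$ shows that $F_m(\sigma)\otimes\sigma^*\subseteq V^{\otimes n}$ lies in the sum of those $V_\bn$ for which each $q^{2m-n_j}$ is an eigenvalue of $K_jK_{j'}$ on $\sigma$. For large $m$, this forces $n_1,\ldots,n_s>0$. By \eqref{EqData}, each such $V_\bn\otimes\mathcal{R}$ is generated over $\mcH_n$ by $M_\bn$. As $\mcH_n$ is finite over the noetherian ring $Z$, the claim follows.

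The annihilator $\mathfrak{i}\subseteq Z$ of $H_\sigma$ has finite codimension by Theorem \ref{TheoAdm}. By the Artin--Rees lemma, $\mathfrak{i}^l\mcV\cap\mcV_1\subseteq\mathfrak{i}\mcV_1\subseteq\mcV_2$ for some $l$. The $\mathcal{R}$-module $\mcV/\mathfrak{i}^l\mcV$ is finite-dimensional, so $\mathfrak{j}\mcV\subseteq\mathfrak{i}^l\mcV$ for an ideal $\mathfrak{j}\subseteq\mathcal{R}$ of finite codimension. Then $H_\sigma$ is a subquotient of the $\mcA_\sigma$-module $\mcV/\mathfrak{j}\mcV$, which has a finite filtration by fibres $P(\zeta)_\sigma$. So $H$ is a subquotient of one of these $P(\zeta)$.
\end{proof}

\subsection{Classification of irreducible $U_q(\mfu(r,s)_a)$-representations}

\begin{Def}
Let $\mcX_k$ be the set of isomorphism classes of simple classical $\mfg_k$-modules $H_+\boxtimes H_-$, of any degree, such that all coordinates of the infinitesimal character of $H_+$ satisfy $|\Imm\lambda_i|<\frac{\pi}{2\hbar}$, and all those of $H_-$ are real.
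\end{Def}

These are exactly the simple subquotients of the $P(\omega,\nu)$ in Proposition \ref{PropPS}. In particular, $\Lambda F_m(H)$ is defined for $H\in\mcX_k$.

\begin{Theorem}\label{TheoClass}
There is a unique degree-preserving bijection $H\mapsto H^q$ from $\bigsqcup_{k=0}^s\mcX_k$ to the set of isomorphism classes of simple $\chi$-integral $U_q(\mfu(r,s)_a)$-modules such that
\begin{equation}\label{EqMatch}
F_m(H^q)\cong\Lambda F_m(H)\quad\textrm{for all }m.
\end{equation}
It has the following properties.
\begin{enumerate}
\item The module $H^q$ is unitarizable if and only if $H$ is.
\item There is a dimension-preserving bijection $\sigma\mapsto\sigma^0$ from the $\chi$-integral $K$-types to the irreducible rational representations of $GL_r\times GL_s$ such that, for $H\in\mcX_k$,
\[
\dim H^q_\sigma=\dim\Hom_{K_{(k)}}(\sigma^0,H\otimes\chi_0^{-1}).
\]
\end{enumerate}
\end{Theorem}

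\begin{proof}
Fix the degree. Call $H\in\mcX_k$ and a simple quantum module \emph{partners} if they are related by \eqref{EqMatch}.

Partners are unique. Indeed, let $H\in\mcX_k$. The identity of $\mathfrak{gl}(V_-)$ acts on $H$ by a scalar. So in any joint eigenvalue of the $X_i$ on $\Lambda F_m(H)$, the number of negative real coordinates is $2km$ plus a constant. Thus the tower determines $k$, and uniqueness follows from Propositions \ref{PropLus} and \ref{PropTower}(2).

For existence, let $P=P(\omega,\nu)$ and $P'=P(\zeta)$ be as in Proposition \ref{PropPS}. Every $\zeta\in(\C^\times)^s$ arises in this way. By Proposition \ref{PropSubq} and its classical counterpart, it suffices to show that each simple subquotient of one of these modules has a partner among the simple subquotients of the other.

Let $H$ be a simple subquotient of $P$, and choose $m_0$ with $F_{m_0}(H)\neq0$. Since $F_{m_0}(P')$ is finite-dimensional, $P'$ has a finite filtration whose quotients are either killed by $F_{m_0}$, or are simple modules $H_1',\ldots,H_l'$ not killed by $F_{m_0}$. For large $m$, let $C_m$ be the composition factor of $F_m(H)$ given by Proposition \ref{PropTower}(1). By Proposition \ref{PropPS} and \eqref{EqAltLambda}, $\Lambda C_m$ is a composition factor of $F_m(P')$ which survives $\Alt^{m-m_0}$. So it is a composition factor of some $F_m(H_i')$. One index $i$ occurs for infinitely many $m$.

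Let $m_1\geq m_0$, and take such an $m$ large enough. By Proposition \ref{PropTower}(1), each of $F_m(H)$ and $F_m(H_i')$ has only one composition factor surviving $\Alt^{m-m_1}$. These must be $C_m$ and $\Lambda C_m$. Hence
\[
F_{m_1}(H_i')\cong\Alt^{m-m_1}\Lambda C_m=\Lambda\Alt^{m-m_1}C_m\cong\Lambda F_{m_1}(H).
\]
Applying $\Alt$ gives the same for $m_1<m_0$. So $H_i'$ is a partner of $H$. The argument with $P$ and $P'$ interchanged is identical.

Property (1) follows from Propositions \ref{PropTower}(3) and \ref{PropLus}.

For (2), the $\mcH_n^f$-module $V^{\otimes n}=\bigoplus F_m(\sigma)\otimes\sigma^*$ deforms the $\mcW$-module $V^{\otimes n}=\bigoplus F_m^0(\tau)\otimes\tau^*$, where $F_m^0(\tau)=(\Det^{-m}\otimes V^{\otimes n}\otimes\tau)^{GL_r\times GL_s}$. Rigidity matches the summands and preserves the dimensions of their multiplicity spaces. The matching commutes with $\Alt$, so it gives a bijection $\sigma\mapsto\sigma^0$ independent of $m$. As a $\mcW$-module,
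\[
F_m(H)=\bigoplus_\tau F_m^0(\tau)\otimes\Hom_{K_{(k)}}(\tau,H\otimes\chi_0^{-1}).
\]
The restriction of $\Lambda F_m(H)$ to $\mcH_n^f$ is a deformation of this module, and rigidity gives the formula.
\end{proof}

We combine this with Theorem \ref{TheoAdm}, and with Harish-Chandra's correspondence between unitarizable simple modules and irreducible unitary representations.

\begin{Theorem}\label{TheoMain}
Up to unitary equivalence, the irreducible $\chi$-integral $*$-representations of $U_q(\mfu(r,s)_a)$ correspond bijectively to the triples $(k,\pi_+,\pi_-)$ with the following properties.
\begin{enumerate}
\item We have $0\leq k\leq s$, and $\pi_+$ and $\pi_-$ are classes of irreducible unitary representations of the universal covers of $U(r-k,s-k)$ and $U(k,k)$.
\item After twisting by $1\boxtimes\Det^{-\theta_\pm}$, they are single-valued on $U(r-k)\times U(s-k)$, respectively $U(k)\times U(k)$.
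\item The infinitesimal character of $\pi_+$ satisfies $|\Imm\lambda_i|<\frac{\pi}{2|\log q|}$ for all $i$, and that of $\pi_-$ is real.
\end{enumerate}
For $\chi=\varepsilon$, we have $\theta_+=0$ and $\theta_-=r-s-2a$.
\end{Theorem}

\begin{Rem}\label{RemSL2}
Let $r=s=1$ and $t=q^a-q^{-a}$, and use the notation of \cite{DCDz}. After conjugation by a unitary diagonal matrix, $L_a$ becomes the matrix $L_t$ of that paper, and $x_{11}$ becomes $(q-q^{-1})K_1K_2\,iB_t$. Hence
\[
\mcD\cong U_q(\mathfrak{sl}(2,\R)_t)\otimes\C[(K_1K_2)^{\pm1}],
\]
and for any real $b$ we can take for $\chi$ the character $iB_t\mapsto[b]$, $K_1K_2\mapsto1$. On $P(\zeta)$, the Casimir element acts by $\lambda=\zeta+\zeta^{-1}=\omega_1(q^{2\nu}+q^{-2\nu})$. The eigenvalue $[c]$ of $iB_t$ corresponds to the classical weight $c-a$ if $k=0$, and to the weight $c+a$ if $k=1$.

Inserting the unitary dual of the universal cover of $SL(2,\R)$ gives the classification of \cite[Section 3.1]{DCDz}. For $b=a$, the term $k=0$ yields the $\mathscr{L}_\lambda^\pm$ with $\lambda>-2$, the $\mathscr{D}_n^\pm$ and $\mathscr{I}$. The term $k=1$ yields the $\mathscr{L}_\lambda^\pm$ with $\lambda\leq-2$, the $\mathscr{E}_n^\pm$ and $\mathscr{C}$. For example, $\mathscr{C}$ comes from the trivial representation, whose weight $0$ lies in $2a+\Z$ exactly when $a\in\frac12\Z$.
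\end{Rem}

\begin{Rem}
For $s=1$ and any $r$, the classical unitary duals in Theorem \ref{TheoMain} are known explicitly \cite{Kra73}. Beyond the representations coming from $U(r,1)$, one then finds a copy of the three families with $\lambda\leq-2$ above, with twist $\theta_-$, for each irreducible representation of $U(r-1)$. For general $s$, the term $k=0$ contains all irreducible unitary representations of $U(r,s)$ with real infinitesimal character when $\chi=\varepsilon$. So any more explicit list would include a solution of that classical problem.
\end{Rem}

\section{Outlook and perspectives}

We have proved admissibility for all real forms, but the classification only for the unitary groups. We mention two problems.

\begin{itemize}
\item The Lie algebra $\mfg_k$ is the centralizer of the point $\kappa$ of the compact symmetric space, and $K_{(k)}$ is its stabilizer. Theorem \ref{TheoClass} is thus a Jordan decomposition of representations, in line with the suggestion of \cite{GE26}. We expect such a decomposition for every real form, with suitable covers of the centralizers. The first section applies in general, but we have no substitute for the affine Hecke algebra.
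\item Our bijection is one of sets. It remains to describe how the pieces for different $k$ are glued in the Fell topology, along the boundary of the strip, and to find the Plancherel measure in these coordinates.
\end{itemize}

\end{document}
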